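\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\title[Undecidability of formality and homotopy type]{Formality and homotopy type are undecidable for spaces with infinite cyclic fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\LL}{\widehat{\mathbb{L}}}
\newcommand{\tensor}{\otimes}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

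\begin{abstract}
Homological perturbation theory computes the minimal model of a finite complex one arity at a time. We prove that no algorithm can decide whether the complex is formal, even if it is a closed manifold with fundamental group $\ZZ$. In particular, there is no computable bound on the number of operations that have to be examined. The main step is to realize linear partial differential equations with boundary conditions as linear equations in the homotopy groups of a formal complex with fundamental group $\ZZ$.

The same construction applies integrally. For every finitely presented group $\pi$ that has an element of infinite order, and in every sufficiently large dimension, we find a closed manifold that cannot be recognized among the manifolds with fundamental group $\pi$, up to homotopy equivalence, homeomorphism or diffeomorphism. For simply connected manifolds all of these problems are known to be decidable.
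\end{abstract}

\maketitle

\section{Introduction}
The transfer formulas of homological perturbation theory, in the form given by Berglund \cite{Berglund} for algebras over operads, express each operation $m_r$ of a minimal model as a finite sum. They make it possible to compute as much as one likes of the minimal model of a finite complex. Usually one does so in order to answer a question about the whole model, such as whether the complex is formal. If the complex is simply connected, then almost all $m_r$ vanish for degree reasons, and formality is settled by finitely many obstructions \cite{HS}. Much more is true in that case. Building on Sullivan's work \cite{Sullivan}, Nabutovsky and Weinberger \cite{NW} showed that the homeomorphism and diffeomorphism problems are decidable for simply connected closed manifolds of dimension at least five.

In the presence of a fundamental group there are infinitely many operations, and one needs to know when to stop computing. It has been known since Markov \cite{Markov} that fundamental groups can make topological problems unsolvable. But the unsolvability theorems for the homeomorphism problem that we know of all use complicated groups, and one might hope that the simply connected theory extends to groups as well understood as $\ZZ$.

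In this paper we show that it does not. Formality, homotopy type and diffeomorphism type are all undecidable when the fundamental group is infinite cyclic. The source of the difficulty is the action of this group on Whitehead products.

\subsection*{Statements of results}
A space is \emph{formal} if its algebra of rational polynomial forms is quasi-isomorphic to its cohomology.

\begin{theorem}[Undecidability of formality] \label{thm:formality}
There is no algorithm that decides whether a finite simplicial complex of dimension at most $16$ with fundamental group $\ZZ$ is formal. For every $n\geq 34$, the same is true for triangulated closed $n$-manifolds with fundamental group $\ZZ$.
\end{theorem}

Say that a complex is \emph{formal through arity $r$} if it has a minimal $C_\infty$-model with $m_3=\cdots=m_r=0$.

\begin{corollary} \label{cor:algebra}
\begin{enumerate}
\item Formality and quasi-isomorphism are undecidable for finite dimensional associative dg algebras over $\QQ$.
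\item There is no computable function $r(X)$ such that a finite simplicial complex $X$ with fundamental group $\ZZ$ is formal whenever it is formal through arity $r(X)$.
\end{enumerate}
\end{corollary}

For the next result, fix a set $S\subseteq\NN$ that is recursively enumerable but not recursive.

\begin{theorem}[Unrecognizable manifolds with prescribed fundamental group] \label{thm:recognition}
There is an integer $n_0$ with the following property. Let $\pi$ be a finitely presented group that contains an element of infinite order, and let $n\geq n_0$. Then there are a closed $n$-manifold $M$ and a computable sequence of closed $n$-manifolds $M_0,M_1,\ldots$, all smooth, triangulated and with fundamental group $\pi$, such that
\begin{enumerate}
\item if $m\in S$, then $M_m$ is diffeomorphic and PL homeomorphic to $M$;
\item if $m\notin S$, then $M_m$ is not homotopy equivalent to $M$.
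\end{enumerate}
In particular, homotopy equivalence and homeomorphism are undecidable for closed $n$-manifolds with fundamental group $\ZZ$.
\end{theorem}

We have made no attempt to optimize the dimensions.

\subsection*{Linear systems and their realization}
Both theorems come from one construction. Let $x_1,\ldots,x_k$ be variables, and put $T_i=e^{x_i}$ and $\partial_i=\partial/\partial x_i$. We consider the rings
$$\ZZ[T^{\pm1}]\subseteq \QQ[T^{\pm 1}]\subseteq \QQ[[x]],$$
where $T=(T_1,\ldots,T_k)$ and $x=(x_1,\ldots,x_k)$. Each is closed under $\partial_i$ and under the restriction $f\mapsto f|_{x_i=0}$.

\begin{definition} \label{def:system}
A \emph{system} in $k$ variables consists of finitely many symbols $f_\lambda$ and finitely many equations of the forms
\begin{align*}
&\text{(I)} && \partial_i f_\lambda=\partial_j f_\mu, \quad i\neq j,\\
&\text{(II)} && f_\lambda|_{x_i=0}=f_\mu|_{x_i=0},\\
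&\text{(III)} && \partial_i f_\lambda=\textstyle\sum_\mu c_\mu f_\mu, \quad c_\mu\in\ZZ.
\end{align*}
One of the symbols stands for the zero function, one stands for a given function $F$ called the \emph{datum}, and the others are the \emph{unknowns}. The system is \emph{homogeneous} if it has no equations of type (III).
\end{definition}

\begin{theorem}[Realization theorem] \label{thm:realization}
Given a system in $k\geq 5$ variables and a datum $F\in\ZZ[T^{\pm1}]$, one can effectively construct a finite complex $X(F)$, of dimension at most $2k+6$ and with fundamental group $\ZZ$, with the following properties.
\begin{enumerate}
\item If the system has a solution in $\ZZ[T^{\pm1}]$, then $X(F)\simeq X(0)$. If $X(F)\simeq X(0)$, then it has a solution in $\QQ[T^{\pm1}]$.
\item If the system is homogeneous, then $X(F)$ is formal if and only if the system has a solution in $\QQ[[x]]$.
\end{enumerate}
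\end{theorem}

Solvability in Laurent polynomials encodes Hilbert's tenth problem, and solvability in power series encodes the halting problem.

Several ideas in the proof have antecedents. Anick \cite{Anick} encoded Diophantine equations in graded algebras and in the loop space homology of finite complexes. \v{C}adek, Kr\v{c}\'al, Matou\v{s}ek, Vok\v{r}\'inek and Wagner \cite{CKMVW} encoded them in Whitehead products, to show that the extension problem is undecidable for simply connected complexes. Their equations are quadratic in the unknown homotopy classes. Ours are linear, and this is what allows us to turn a solution into a homotopy equivalence. The passage from Diophantine equations to linear differential equations goes back to Adler \cite{Adler}, see also \cite{DL}. Counter machines were used by Kharlampovich in her work on solvable groups and Lie algebras, see \cite{KS}.

\subsection*{Outline of the paper}
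Section \ref{section:background} recalls the facts about minimal models that we use. Section \ref{section:systems} treats the two undecidable problems about systems. In Section \ref{section:coefficients} we build a complex in which Whitehead products act as differentiation and restriction. The two parts of Theorem \ref{thm:realization} are proved in Sections \ref{section:homotopy} and \ref{section:formality}. In Section \ref{section:manifolds} we pass to manifolds and deduce Theorems \ref{thm:formality} and \ref{thm:recognition}. Section \ref{section:example} gives an example and the proof of Corollary \ref{cor:algebra}.

\subsection*{Conventions}
Complexes are connected and pointed, and cohomology has rational coefficients. We only form Whitehead products of classes of odd dimension at least $3$. On such classes the product is bilinear and antisymmetric, satisfies the Jacobi identity without signs, and is preserved by the action of the fundamental group \cite[Chapter X]{Whitehead}. Here and in Lie algebras we write $u\cdot v=[u,v]$, and $u\cdot v\cdot w$ means $[u,[v,w]]$.

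\section{Background on minimal models} \label{section:background}
Let $X$ be a finite complex and let $A(X)$ be its algebra of polynomial forms. The transfer theorem \cite{Berglund}, applied to a contraction of $A(X)$ onto $H^*(X)$, gives a minimal $C_\infty$-structure $m_2,m_3,\ldots$ on $H^*(X)$. It is unique up to isomorphism and determines $A(X)$ up to quasi-isomorphism \cite{Kadeishvili}.

This structure is a coderivation differential on a cofree Lie coalgebra. Its dual is a differential
$$d=d_2+d_3+\cdots$$
on the completed free graded Lie algebra $\LL(V)$, where $V_\ell=\widetilde H_{\ell+1}(X;\QQ)$. The component $d_r$ is dual to $m_r$ and sends generators to brackets of length $r$. We call $(\LL(V),d)$, or any complete dg Lie algebra isomorphic to it, a \emph{minimal Lie model} of $X$. Isomorphisms of $C_\infty$-structures are dual to continuous isomorphisms of dg Lie algebras. Therefore
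\begin{equation} \label{eq:criterion}
X \text{ is formal}\quad\Longleftrightarrow\quad (\LL(V),d)\cong(\LL(V),d_2).
\end{equation}

Lie models can be read off from a cell structure. In the simply connected case this is classical, see \cite[\S 24]{FHT}. The general case is due to Buijs, F\'elix, Murillo and Tanr\'e \cite[Chapters 7--12]{BFMT}.

\begin{theorem} \label{thm:cells}
Let $X$ be built from a point in finitely many steps, each of which either forms the wedge with a sphere of positive dimension or attaches a cell of dimension at least $3$. Then there are a complete free dg Lie algebra $L$ and homomorphisms $h\colon\pi_{\ell+1}(X)\to H_\ell(L)$, $\ell\geq1$, built in the same steps and compatibly with the inclusions, as follows.
\begin{enumerate}
\item A sphere $S^{\ell+1}$ contributes a generator of degree $\ell$ that is a cycle. If $\ell\geq 1$, it represents the image of that sphere under $h$.
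\item A cell attached along $\varphi\in\pi_{\ell+1}$ contributes a generator of degree $\ell+1$, whose differential may be taken to be any cycle representing $h(\varphi)$.
\end{enumerate}
With suitable sign conventions, $h$ takes Whitehead products to Lie brackets, and it takes the action of a circle with generator $t$ to $\exp(\ad t)$. If the differential of $L$ is decomposable, then $L$ is a minimal Lie model of $X$.
\end{theorem}

\section{Two undecidable problems} \label{section:systems}
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Matiyasevich}, there is a polynomial $P=\sum_\nu c_\nu u^\nu\in\ZZ[u_1,\ldots,u_k]$ such that $m\in S$ if and only if $P$ has a zero $\alpha\in\ZZ^k$ with $\alpha_1=m$. Adding unused variables, we may assume that $k\geq5$. We write $\varepsilon_i$ for the standard basis vectors of $\ZZ^k$.

\begin{proposition} \label{prop:diophantine}
There is a system in $k$ variables such that, for the datum $F=T_1^m$, it has a solution in $\ZZ[T^{\pm1}]$ if $m\in S$, and no solution in $\QQ[T^{\pm1}]$ if $m\notin S$.
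\end{proposition}

\begin{proof}
Take unknowns $f_\nu$ for $\nu\in\NN^k$ with $|\nu|\leq\deg P$, and unknowns $g_2,\ldots,g_{k-1}$. Put $g_1=f_{(0,\ldots,0)}$ and $g_k=F$. The equations are
$$\partial_i f_\nu=f_{\nu+\varepsilon_i}\quad(|\nu|<\deg P),\qquad 0=\sum_\nu c_\nu f_\nu,\qquad g_{j-1}|_{x_j=0}=g_j|_{x_j=0}\quad(2\leq j\leq k).$$
The middle equation is of type (III), with the zero function on the left.

If $P(\alpha)=0$ and $\alpha_1=m$, then $f_\nu=\alpha^\nu T^\alpha$ and $g_j=T_1^m\prod_{i>j}T_i^{\alpha_i}$ form a solution. Conversely, consider a solution with $g_1=\sum_\alpha \gamma_\alpha T^\alpha$. The first two groups of equations give $P(\alpha)\gamma_\alpha=0$ for all $\alpha$. The third gives $g_1(T_1,1,\ldots,1)=T_1^m$. Hence $\gamma_\alpha\neq0$ for some $\alpha$ with $\alpha_1=m$, and this $\alpha$ is a zero of $P$.
\end{proof}

A \emph{two-counter machine} has two counters with values in $\NN$ and finitely many states, among them an initial state $q_0$ and a different halting state. Every state $q$ other than the halting state carries one instruction, of one of the following kinds, where $i\in\{1,2\}$.
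\begin{enumerate}
\item[(A)] Add one to counter $i$ and go to $q'$.
\item[(B)] If counter $i$ is zero, go to $q''$. Otherwise subtract one from it and go to $q'$.
\end{enumerate}
It is undecidable whether such a machine halts when started with both counters zero \cite[Chapter 14]{Minsky}. Say that it \emph{halts in space $N$} if it halts and the sum of the counters never exceeds $N$.

\begin{proposition} \label{prop:machine}
Let $F=T_1T_2T_3T_4T_5$, and let $F_N$ be the homogeneous part of degree $N$ of this power series. From a two-counter machine one can effectively construct a homogeneous system in five variables that has a solution in $\QQ[[x]]$ for the datum $F_N$ if and only if the machine does not halt in space $N$. It has a solution for the datum $F$ if and only if the machine does not halt.
\end{proposition}

\begin{proof}
Take a symbol $f_q$ for each state, the symbol of the halting state being the datum, and one more unknown $g$. For an instruction of kind (A) impose
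$$\partial_3f_q=\partial_if_{q'},$$
and for one of kind (B) impose
$$\partial_if_q=\partial_3f_{q'},\qquad f_q|_{x_i=0}=f_{q''}|_{x_i=0}.$$
Finally impose $f_{q_0}|_{x_1=0}=g|_{x_1=0}$ and $g|_{x_2=0}=0$. There is a $g$ satisfying these last two equations if and only if $f_{q_0}|_{x_1=x_2=0}=0$. A family of power series is a solution exactly when its homogeneous parts of each degree are, so it suffices to prove the statement about $F_N$.

Write power series as $f=\sum_\alpha f(\alpha)x^\alpha/\alpha!$. Then $(\partial_if)(\alpha)=f(\alpha+\varepsilon_i)$, and $F(\alpha)=1$ for all $\alpha$. Let the machine act on pairs $(q,\alpha)$ with $\alpha\in\NN^5$ and $|\alpha|=N$ in the following way. The counters are $\alpha_1$ and $\alpha_2$. An addition takes its unit from $\alpha_3$, and the machine is stuck if none is available. A subtraction returns the unit to $\alpha_3$. In degree $N$, the system says that $f_q(\alpha)$
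\begin{itemize}
\item is unchanged by every move,
\item equals $1$ if $q$ is the halting state, and
\item equals $0$ if $q=q_0$ and $\alpha_1=\alpha_2=0$.
\end{itemize}
If the machine halts in space $N$, these conditions are contradictory along the run that starts at $(q_0,N\varepsilon_3)$. If not, we obtain a solution by setting $f_q(\alpha)=1$ when the run from $(q,\alpha)$ reaches the halting state, and $f_q(\alpha)=0$ otherwise.
\end{proof}

\section{Differentiation by Whitehead products} \label{section:coefficients}
Fix $k\geq5$. Start with the wedge of a circle, whose class we denote by $T$, and, for each $1\leq i\leq k$, five $3$-spheres $a_i,b_i,e_i,r_i,s_i$ and one $5$-sphere $p_i$.

\begin{definition}
Let $Z$ be obtained from this wedge by attaching one cell for each of the following relations.
\begin{align}
&Tb_i=b_i,\quad Te_i=e_i,\quad Tr_i=r_i,\quad Ts_i=s_i, \label{Z1}\\
&Tp_i=p_i+[r_i,s_i], \label{Z2}\\
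&[p_i,a_j]=[s_i,a_j]=0\quad\text{for all $i,j$}, \label{Z3}\\
&[r_i,a_j]=[e_i,a_j]=[r_i,r_j]=0\quad\text{for $i\neq j$}, \label{Z4}\\
&[e_i,a_i]=[r_i,b_i]. \label{Z5}
\end{align}
\end{definition}
The complex $Z$ has dimension $8$ and fundamental group $\ZZ$. Define an additive map $\ZZ[T_1^{\pm1},\ldots,T_k^{\pm 1}]\to\pi_{2k+1}(Z)$, $f\mapsto\br f$, by
$$\br{T_1^{\alpha_1}\cdots T_k^{\alpha_k}}=(T^{\alpha_1}a_1)\cdot(T^{\alpha_2}a_2)\cdot\ \cdots\ \cdot(T^{\alpha_k}a_k).$$

\begin{lemma} \label{lemma:identities}
For every $f$ and all $i\neq j$,
$$p_i\cdot\br f=s_i\cdot r_i\cdot\br{\partial_if},\qquad r_i\cdot r_j\cdot\br f=r_j\cdot r_i\cdot\br f,\qquad e_i\cdot\br f=e_i\cdot\br{f|_{x_i=0}}.$$
\end{lemma}

\begin{proof}
Put $z_i=[r_i,s_i]$. By \eqref{Z1} and \eqref{Z2} we have $Tz_i=z_i$ and $T^{-m}p_i=p_i-mz_i$ for all $m\in\ZZ$. Using \eqref{Z3}, we get
$$[p_i,T^ma_j]=T^m[p_i-mz_i,a_j]=-m[z_i,T^ma_j].$$
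If $j\neq i$, then $r_i$ and $s_i$ annihilate $T^ma_j$, and hence so does $z_i$. Since bracketing with a class is a derivation, it follows that $p_i\cdot\br f=-z_i\cdot\br{\partial_if}$. The class $s_i$ annihilates every $T^ma_j$, so
$$-z_i\cdot\br g=s_i\cdot r_i\cdot\br g-r_i\cdot s_i\cdot\br g=s_i\cdot r_i\cdot\br g$$
for all $g$. This proves the first identity. The second follows from $[r_i,r_j]=0$. For the third, note that $e_i$ annihilates $T^ma_j$ for $j\neq i$, and that
$$[e_i,T^ma_i]=T^m[r_i,b_i]=[r_i,b_i]$$
does not depend on $m$.
\end{proof}

We use these identities to translate a system into linear equations in homotopy groups. Introduce a variable $y_\lambda$ of dimension $2k+1$ for every unknown $f_\lambda$. For the symbol of the zero function put $y_\lambda=0$, and for the symbol of the datum put $y_\lambda=\Phi$, where $\Phi$ is a parameter. For each equation of type (I), introduce two more variables $w,w'$ of dimension $2k+3$. To the equations of Definition \ref{def:system} we assign the expressions
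\begin{align*}
&\text{(I)} && p_i\cdot y_\lambda-s_i\cdot w,\qquad r_j\cdot w-r_i\cdot w',\qquad p_j\cdot y_\mu-s_j\cdot w',\\
&\text{(II)} && e_i\cdot(y_\lambda-y_\mu),\\
&\text{(III)} && p_i\cdot y_\lambda-\textstyle\sum_\mu c_\mu\, s_i\cdot r_i\cdot y_\mu.
\end{align*}
Write $y$ for the list of all the variables, including the $w$ and $w'$, and write $R(y;\Phi)$ for the list of all the expressions. Two features will be important. The expressions are linear in the pair $(y,\Phi)$. And if the system is homogeneous, then each term is a single bracket; this is the reason for introducing $w$ and $w'$.

\begin{lemma} \label{lemma:forward}
If the system has a solution $(f_\lambda)$ in $\ZZ[T^{\pm1}]$ for the datum $F$, then $R(y;\br F)=0$ has a solution in $\pi_*(Z)$.
\end{lemma}

\begin{proof}
Put $y_\lambda=\br{f_\lambda}$, $w=r_i\cdot\br{\partial_if_\lambda}$ and $w'=r_j\cdot\br{\partial_jf_\mu}$, and apply Lemma \ref{lemma:identities}.
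\end{proof}

For the converse we need a Lie algebra in which the relations of $Z$ hold and from which functions can be recovered. Let $O$ be one of the two rings $\QQ[T^{\pm1}]$ and $\QQ[x]$ in a single variable, where $T=e^x$, and let $\partial=d/dx$. Put
$$Q_i=Oa_i\oplus Oa_i'\oplus Oa_i''\oplus\QQ b_i\oplus\QQ b_i',\qquad Q=Q_1\oplus\cdots\oplus Q_k,$$
where the five summands of $Q_i$ have degrees $2,4,6,2,4$. Define operators on $Q$ by
\begin{gather*}
r_i(fa_i)=fa_i',\qquad r_i(b_i)=b_i',\qquad s_i(fa_i')=fa_i'',\\
p_i(fa_i)=(\partial f)a_i'',\qquad e_i(fa_i)=(f|_{x=0})\,b_i',
\end{gather*}
each being zero on the summands not listed for it. The operator $[r_i,s_i]$ sends $fa_i$ to $-fa_i''$ and vanishes on the other summands. There is one further operator, depending on $O$.
\begin{itemize}
\item If $O=\QQ[T^{\pm1}]$, let $T$ act by multiplication on the copies of $O$ and fix $b_i,b_i'$. Then $T$ commutes with $e_i,r_i,s_i$. Since $T\partial(T^{-1}f)=\partial f-f$, we have $Tp_iT^{-1}=p_i+[r_i,s_i]$.
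\item If $O=\QQ[x]$, let $t$ act as multiplication by $x$ on the copies of $O$ and annihilate $b_i,b_i'$. Then $t$ commutes with $e_i,r_i,s_i$. Since $x\partial f-\partial(xf)=-f$, we have $[t,p_i]=[r_i,s_i]$.
\end{itemize}

Let $\mathfrak e$ be the Lie algebra of operators generated by the $e_i,p_i,r_i,s_i$, together with $t$ in the second case. It acts by derivations on the tensor algebra of $Q$. We regard the latter as a Lie algebra under the commutator and form
$$\g=\mathfrak e\ltimes\bigoplus_{m\geq1}Q^{\tensor m}.$$
The relations \eqref{Z3}--\eqref{Z5} hold in $\g$. In the first case $T$ acts on $\g$ by automorphisms, \eqref{Z1} and \eqref{Z2} hold too, and we define $\br f\in\g$ by the same formula as before.

In the second case we have instead
\begin{equation} \label{eq:infinitesimal}
[t,b_i]=[t,e_i]=[t,r_i]=[t,s_i]=0,\qquad [t,p_i]=[r_i,s_i],
\end{equation}
and we define
\begin{equation} \label{eq:series}
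\br{x_1^{\alpha_1}\cdots x_k^{\alpha_k}}=\big((\ad t)^{\alpha_1}a_1\big)\cdot\ \cdots\ \cdot\big((\ad t)^{\alpha_k}a_k\big).
\end{equation}
Give $x,a_i,b_i$ weight $1$, give $a_i',b_i'$ weight $2$, and give $a_i''$ weight $3$. Then the operators $t,e_i,p_i,r_i,s_i$ have weight $1$, so $\g$ is graded by weight. Let $\widehat\g$ be the product of its weight components. Formula \eqref{eq:series} defines $\br f\in\widehat\g$ for every $f\in\QQ[[x]]$.

\begin{lemma} \label{lemma:backward}
If $O=\QQ[T^{\pm1}]$ and $R(y;\br F)=0$ has a solution in $\g$, then the system with datum $F$ has a solution in $\QQ[T^{\pm1}]$. If $O=\QQ[x]$ and $R(y;\br F)=0$ has a solution in $\widehat\g$, then the system has a solution in $\QQ[[x]]$.
\end{lemma}

\begin{proof}
Let $\pr$ be the projection from $\g$ onto the summand $Q_1\tensor\cdots\tensor Q_k$. It commutes with the action of $\mathfrak e$. In the second case we use its extension to $\widehat\g$.

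Define $f_\lambda$ to be the coefficient of $a_1\tensor\cdots\tensor a_k$ in $\pr(y_\lambda)$. It belongs to $O^{\tensor k}$ or to its completion, that is, to $\QQ[T^{\pm1}]$ or to $\QQ[[x]]$ in $k$ variables. We have $\pr\br F=F\,a_1\tensor\cdots\tensor a_k$, so the symbol of the datum receives the value $F$.

We verify the equations by comparing coefficients, mentioning only the tensor factors that differ from $a_1,\ldots,a_k$. In the expression of type (II), the coefficient of $b_i'$ is $(f_\lambda-f_\mu)|_{x_i=0}$. In the expression of type (III), the coefficient of $a_i''$ is $\partial_if_\lambda-\sum_\mu c_\mu f_\mu$. For type (I), let $g$ be the coefficient of $a_i'$ in $\pr(w)$ and let $g'$ be the coefficient of $a_j'$ in $\pr(w')$. In the three expressions, take the coefficients of $a_i''$, of $a_i'$ and $a_j'$ together, and of $a_j''$, respectively. They are
$$\partial_if_\lambda-g,\qquad g-g',\qquad\partial_jf_\mu-g'.$$
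All of these coefficients vanish, so the $f_\lambda$ solve the system.
\end{proof}

\section{Homotopy type} \label{section:homotopy}
\begin{definition}
Let $W$ be the wedge of $Z$ with one sphere of the appropriate dimension for each variable in the list $y$. For $F\in\ZZ[T^{\pm1}]$, let $X(F)$ be obtained from $W$ by attaching one cell along each class in the list $R(y;\br F)$.
\end{definition}
The cells of $X(F)$ outside $Z$ have dimensions between $2k+1\geq11$ and $2k+6$. The attaching maps are explicit composites of pinch maps, reflections, Whitehead maps and the maps that define the action of $\pi_1$. Using piecewise linear representatives of these, one can effectively triangulate a complex of the same homotopy type and dimension.

With Theorem \ref{thm:recognition} in mind, we prove the first part of Theorem \ref{thm:realization} in a more general form. Let $K$ be a finite complex of dimension at most $2$ that contains a circle of infinite order in $\pi_1(K)$. Glue along this circle to form
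$$Z_K=K\cup_{S^1}Z,\qquad X_K(F)=K\cup_{S^1}X(F).$$
These complexes have the same fundamental group as $K$.

\begin{proposition} \label{prop:homotopy}
If the system with datum $F$ has a solution in $\ZZ[T^{\pm1}]$, then $X_K(F)$ and $X_K(0)$ are simple homotopy equivalent. If $X_K(F)$ and $X_K(0)$ are homotopy equivalent, then the system has a solution in $\QQ[T^{\pm1}]$.
\end{proposition}

\begin{proof}
Suppose that there is a solution in $\ZZ[T^{\pm1}]$. By Lemma \ref{lemma:forward}, there are classes $\varphi$ in $\pi_*(Z)$ with $R(\varphi;\br F)=0$. Consider the self-map of $W$ that is the identity on $Z$ and is given by $y\mapsto y-\varphi$ on the other spheres. It is a homotopy equivalence, with inverse $y\mapsto y+\varphi$. By linearity it sends $R(y;0)$ to
$$R(y-\varphi;0)=R(y;\br F)-R(\varphi;\br F)=R(y;\br F).$$
Hence it extends to a homotopy equivalence $X(0)\to X(F)$ that is the identity on $Z$. This equivalence is simple, because the Whitehead group of $\ZZ$ is trivial. By the sum theorem it remains simple after $K$ is glued on \cite{Cohen}.

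Conversely, suppose that $X_K(F)\simeq X_K(0)$. In both complexes, $Z_K$ is the $8$-skeleton as well as the $9$-skeleton. By cellular approximation, a homotopy equivalence between them restricts to a self-equivalence of $Z_K$. The complex $X_K(0)$ retracts onto $Z_K$, by sending the spheres $y$ to the base point. It follows that the inclusion $Z_K\to X_K(F)$ has a left homotopy inverse. Applying it to the spheres $y$, we obtain a solution of $R(y;\br F)=0$ in $\pi_*(Z_K)$.

The universal cover of $Z_K$ is the union of $\widetilde K$ and copies of $\widetilde Z$, each attached along the line that covers the circle. Collapse $\widetilde K$ and all copies of $\widetilde Z$ except the one through the base point. This gives a map to $Z'=\widetilde Z/\RR$. The complex $Z'$ is obtained from a wedge of spheres $T^mv$, where $m\in\ZZ$ and $v$ runs through the $a_i,b_i,e_i,p_i,r_i,s_i$, by attaching cells along all translates of the relations \eqref{Z1}--\eqref{Z5}. The collapsing map sends the class $T^mv$ to the sphere of the same name.

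We thus have a solution in $\pi_*(Z')$. By compactness we have one in $\pi_*(Z'')$ for a finite subcomplex $Z''\subseteq Z'$, which we may take to be a finite subwedge with finitely many of the cells attached. Let $L''$ be the Lie model of $Z''$ given by Theorem \ref{thm:cells}, and take $O=\QQ[T^{\pm1}]$. Send the generator of each sphere $T^mv$ to $T^mv\in\g$, and send the generators of the other cells to zero. Since the relations and their translates hold in $\g$, this defines a morphism from $L''$ to $\g$ with zero differential. The composite
$$\pi_{*+1}(Z'')\xrightarrow{\ h\ }H_*(L'')\longrightarrow\g$$
carries our solution to a solution in $\g$, and Lemma \ref{lemma:backward} finishes the proof.
\end{proof}

The case $K=S^1$ is Theorem \ref{thm:realization}(1).

\section{Formality} \label{section:formality}
The relations \eqref{Z1} and \eqref{Z2} involve $T=\exp(\ad t)$, so they are not quadratic as they stand. We first check that the higher terms can be removed.

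\begin{proposition} \label{prop:Z}
The complex $Z$ has a minimal Lie model $L_Z$ with purely quadratic differential. Its generators are the cycles $t,a_i,b_i,e_i,p_i,r_i,s_i$ and, for each of the relations \eqref{Z3}--\eqref{Z5} and \eqref{eq:infinitesimal}, one generator whose differential is that relation.
\end{proposition}

\begin{proof}
Write $\tau=\ad t$, and omit the index $i$. In the model of Theorem \ref{thm:cells}, the cells for \eqref{Z3}--\eqref{Z5} already have the required differentials. The remaining cells give generators $\bar v$, for $v=b,e,r,s$, and $\bar p$, with
$$d\bar v=(e^\tau-1)v,\qquad d\bar p=(e^\tau-1)p-[r,s].$$
Define power series $B$ and $C$ by
$$B(\tau)=\frac{\tau}{e^\tau-1}=1+\tau C(\tau).$$
Replace each $\bar v$ by $B(\tau)\bar v$, whose differential is $\tau v$. With these new generators, replace $\bar p$ by
$$B(\tau)\bar p+C(\tau)\big([\bar r,s]+[r,\bar s]\big).$$
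The differential of this element is
$$\tau p-B(\tau)[r,s]+C(\tau)\tau[r,s]=[t,p]-[r,s].$$
Both substitutions are the identity modulo brackets, so they are changes of free generators.
\end{proof}

Since the differential of $L_Z$ is homogeneous, $H_*(L_Z)$ is the product of its components of fixed bracket length. Formula \eqref{eq:series} defines a cycle $\br f\in L_Z$ for every $f\in\QQ[[x]]$. If $f\in\ZZ[T^{\pm1}]$, this cycle represents the image under $h$ of the homotopy class $\br f$. The identities of Lemma \ref{lemma:identities} therefore hold in $H_*(L_Z)$ for Laurent polynomials. Both sides of each identity are linear and continuous in $f$, and $\QQ[T^{\pm1}]$ is dense in $\QQ[[x]]$. So they hold for all power series.

From now on, let the system be homogeneous. For $F\in\QQ[[x]]$, let $L(F)$ be obtained from $L_Z$ by freely adjoining cycles $y$, together with generators $c$, one for each expression in the list $R$, such that
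$$dc=R(y;\br F).$$
If $F\in\ZZ[T^{\pm1}]$, then $L(F)$ is a minimal Lie model of $X(F)$ by Theorem \ref{thm:cells}. The terms of $dc$ that involve a variable $y$ have bracket length $2$, and those that involve $\br F$ have length at least $k+1$. Thus the differential of $L(0)$ is the quadratic part of the differential of $L(F)$.

\begin{proposition} \label{prop:models}
Let $F,G\in\QQ[[x]]$.
\begin{enumerate}
\item If the system with datum $F-G$ has a solution in $\QQ[[x]]$, then $L(F)\cong L(G)$.
\item If $L(F)\cong L(0)$, then the system with datum $F$ has a solution in $\QQ[[x]]$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The formulas in the proof of Lemma \ref{lemma:forward} give cycles $\varphi$ in $L_Z$ such that $R(\varphi;\br{F-G})$ vanishes in homology. Choose elements $\gamma$ of $L_Z$ with $d\gamma=R(\varphi;\br{F-G})$. Define $L(G)\to L(F)$ to be the identity on $L_Z$, and
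$$y\mapsto y-\varphi,\qquad c\mapsto c-\gamma$$
on the other generators. This map is invertible. It commutes with the differentials, because
$$d(c-\gamma)=R(y;\br F)-R(\varphi;\br{F-G})=R(y-\varphi;\br G).$$

(2) The generators of $L_Z$ have degrees between $0$ and $7$, and the other generators have degree at least $10$. An isomorphism $L(F)\to L(0)$ and its inverse therefore both preserve $L_Z$. The Lie algebra $L(0)$ retracts onto $L_Z$, by sending $y$ and $c$ to zero. Hence there is a retraction $\rho\colon L(F)\to L_Z$ of dg Lie algebras.

Take $O=\QQ[x]$. By Proposition \ref{prop:Z} there is a continuous morphism $L_Z\to\widehat\g$, where the target has zero differential, that sends $t,a_i,b_i,e_i,p_i,r_i,s_i$ to the elements of the same names and the other generators to zero. It sends $\br F$ to $\br F$. Since $R(\rho(y);\br F)=d\rho(c)$, the images of the $\rho(y)$ solve $R(y;\br F)=0$ in $\widehat\g$. Now apply Lemma \ref{lemma:backward}.
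\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:realization}]
Part (1) was proved in Section \ref{section:homotopy}. By \eqref{eq:criterion}, the complex $X(F)$ is formal if and only if $L(F)\cong L(0)$. Part (2) therefore follows from Proposition \ref{prop:models}.
\end{proof}

\section{Closed manifolds} \label{section:manifolds}
Let $X$ be a finite simplicial complex of dimension at most $D$, where $D\geq2$, and let $n\geq2D+2$. Embed $X$ linearly in $\RR^{n+1}$, and let $M(X)$ be the boundary of a regular neighborhood. This is a closed orientable $n$-manifold with a natural smooth structure, and a triangulation of it can be computed from $X$. By general position, the projection $\rho\colon M(X)\to X$ is $(n-D)$-connected. In particular, it is an isomorphism on fundamental groups and it has a homotopy section $\sigma$.

\begin{proposition} \label{prop:manifolds}
Let $X$ and $X'$ be finite complexes of dimension at most $D$.
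\begin{enumerate}
\item If $X$ and $X'$ are simple homotopy equivalent, then $M(X)$ and $M(X')$ are diffeomorphic and PL homeomorphic.
\item If $M(X)\simeq M(X')$, then $X\simeq X'$.
\item $M(X)$ is formal if and only if $X$ is formal.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) In this range of dimensions, the trivial thickening of a complex depends only on its simple homotopy type \cite{Mazur,Wall}.

(2) The composite $X\to M(X)\to M(X')\to X'$ is an isomorphism on $\pi_i$ for $i\leq D$. Since both complexes have dimension at most $D$, it is a homotopy equivalence.

(3) Write $M=M(X)$ and $H=H^*(X)$. If $M$ is formal, there is an isomorphism $H^*(M)\cong A(M)$ in the homotopy category of commutative dg algebras that induces the identity in cohomology. The composite
$$H\xrightarrow{\ \rho^*\ }H^*(M)\cong A(M)\xrightarrow{\ \sigma^*\ }A(X)$$
then shows that $X$ is formal.

Conversely, suppose that $X$ is formal. The map $\rho$ has a relative Sullivan model with generators $U$ in degrees at least $n-D$. Changing the base to $H$, we obtain a model $H\tensor\Lambda U$ of $M$. Since $H$ vanishes above degree $D$, the ideal $J$ generated by $U$ is closed under the differential, and the model is $H\oplus J$. The cohomology of $J$ is $H^{\geq n-D}(M)$.

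Let $\epsilon\colon J\to\QQ[-n]$ be a chain map that represents evaluation on the fundamental class. The map of dg $H$-modules
$$J\longrightarrow H^\vee[-n],\qquad u\longmapsto\big(v\mapsto\epsilon(uv)\big),$$
is a quasi-isomorphism by Poincar\'e duality. It vanishes on $J^2$, which lies in degrees at least $2(n-D)>n$. It therefore extends to a quasi-isomorphism of algebras from $H\oplus J$ to the square-zero extension $H\oplus H^\vee[-n]$. The latter has zero differential, so $M$ is formal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formality}]
Given a two-counter machine, form the homogeneous system of Proposition \ref{prop:machine} and the complex $X(F)$, where $k=5$ and $F=T_1\cdots T_5$. This complex has dimension at most $16$ and fundamental group $\ZZ$. By Theorem \ref{thm:realization}(2), it is formal if and only if the machine does not halt. By Proposition \ref{prop:manifolds}(3) with $D=16$, the same is true of the $n$-manifold $M(X(F))$, for every $n\geq34$.
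\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:recognition}]
Take the system in $k$ variables of Proposition \ref{prop:diophantine}, and put $D=2k+6$ and $n_0=2D+2$. Choose a finite $2$-complex $K$ with fundamental group $\pi$ that contains a circle representing an element of infinite order. For $n\geq n_0$, put
$$M=M\big(X_K(0)\big),\qquad M_m=M\big(X_K(T_1^m)\big).$$
If $m\in S$, the system with datum $T_1^m$ has a solution in $\ZZ[T^{\pm1}]$. By Propositions \ref{prop:homotopy} and \ref{prop:manifolds}(1), $M_m$ is then diffeomorphic and PL homeomorphic to $M$. If $M_m\simeq M$, then by Propositions \ref{prop:manifolds}(2) and \ref{prop:homotopy} the system has a solution in $\QQ[T^{\pm1}]$, so $m\in S$.
\end{proof}

\section{Example: late obstructions to formality} \label{section:example}
The construction shows how long the transfer formulas can run before they reveal that a complex is not formal. Let $X=X(F)$ be the complex associated with a two-counter machine in the proof of Theorem \ref{thm:formality}, and suppose that the machine does not halt in space $N$. By Proposition \ref{prop:machine}, the system has a solution for the datum $F_0+\cdots+F_N$. By Proposition \ref{prop:models}(1),
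$$L(F)\cong L(F_{N+1}+F_{N+2}+\cdots).$$
On the right, every term of the differential that is not quadratic has bracket length at least $N+7$. So $X$ is formal through arity $N+6$.

For instance, take the machine that adds one to a counter $N+1$ times and then halts. The resulting complex has dimension at most $16$, fundamental group $\ZZ$, and a minimal model with
$$m_3=m_4=\cdots=m_{N+6}=0,$$
but it is not formal. Small machines can halt after using a very large amount of space, and this gives the second part of the corollary.

\begin{proof}[Proof of Corollary \ref{cor:algebra}]
(1) The simplicial cochains of a finite ordered simplicial complex $X$ form a finite dimensional dg algebra, which is quasi-isomorphic to $A(X)$ as an associative algebra. In characteristic zero, a commutative dg algebra is formal if and only if it is formal as an associative algebra \cite{Saleh,CPRW}. Thus $X$ is formal if and only if its cochain algebra is quasi-isomorphic to its cohomology algebra. Both algebras are computable from $X$, so the claim follows from Theorem \ref{thm:formality}.

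(2) Suppose that such a function $r$ exists. Given a machine, construct $X$ and compute $N=r(X)$. If the machine does not halt in space $N$, then $X$ is formal through arity $N$. Hence $X$ is formal, and the machine does not halt at all. Whether a machine halts in space $N$ is decidable, since only finitely many configurations are involved. We would thus have solved the halting problem.
\end{proof}

\end{document}
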